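\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\K}{\mathbf K}
\newcommand{\eps}{\varepsilon}
\begin{document}

\title[Interior points in projections of products]{Interior points in all projections of cartesian products of self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of the L\'opez--Moreira projection theorem that gives interior points and has no exceptional parameters.

Let $K$ be a self-similar set of dimension $d$ in $\F=\R$ or $\C$, whose multipliers generate a dense subgroup of $\R_+$ or $\C^*$. Let $\pi:\F^n\to\R^k$ be a surjective linear map. If $\F=\C$, assume that $\pi$ is complex linear or that some generator of $K$ reverses orientation. Put
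$$\m=\min\{|I|\,d+\dim\pi(\F^{I^c}):\ \emptyset\ne I\subset\{1,\ldots,n\}\}.$$

\begin{thm*}
\emph{(i)} If $\m>k$, then $\pi(K^n)$ is the closure of its interior.

\emph{(ii)} If $\m\le k$, then $\dim_H\pi(K^n)=\m$. If moreover the open set condition holds and $d<\dim_\R\F$, then $\pi(K^n)$ has zero Lebesgue measure.
\end{thm*}

No Diophantine condition is needed, and (i) also holds for $C^1$ maps.
\end{abstract}
\maketitle

\section{Introduction}

Marstrand's theorem \cite{Ma} says that almost every projection of a planar Borel set is as large as its dimension permits. L\'opez and Moreira \cite{LM} found the corresponding statement for a cartesian product, when the projection is fixed and the factors are moved by similarities. We recall it for factors in the line or the plane.

Let $\F$ be $\R$ or $\C$, let $m=\dim_\R\F$, and let $G$ be $\R_+$ or $\C^*$ accordingly. Let $\pi:\F^n\to\R^k$ be a surjective real linear map. For $I\subset\{1,\ldots,n\}$, let $r(I)$ be the dimension of the image of the coordinate subspace $\F^I$. Given $d_1,\ldots,d_n\ge0$, put
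\begin{equation}\label{defm}
\m=\min_{I\neq\emptyset}\Big(\sum_{i\in I}d_i+r(I^c)\Big).
\end{equation}
For $t\in\F^n$ write $\pi_t(x)=\pi(t_1x_1,\ldots,t_nx_n)$.

\begin{thm*}[L\'opez--Moreira]
Let $K_i\subset\F$ be Borel sets of dimensions $d_i$, and let $\K=K_1\times\cdots\times K_n$.

\emph{(i)} If $\m>k$, then $\pi_t(\K)$ has positive Lebesgue measure for almost every $t$.

\emph{(ii)} If $\m\le k$ and $\dim_H\K=\sum d_i$, then $\dim_H\pi_t(\K)=\m$ for almost every $t$.
\end{thm*}

Two problems about Cantor sets are proposed in \cite{LM}. One is to find open sets in the projection when $\m>k$. The other is to obtain the dimension formula under explicit irrationality conditions. Here we ask for both at once: open sets, under an explicit irrationality condition.

The first problem goes back to Palis. Moreira and Yoccoz \cite{MY} solved it for generic pairs of nonlinear regular Cantor sets, and L\'opez's thesis \cite{Lo} takes up the case of several factors. For self-similar sets, Takahashi \cite{Ta} creates an interval in the sum by a perturbation with more freedom than Palis allowed. The general interior theorem of Peres and Schlag \cite{PSc} requires dimension greater than $2k$.

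On the second problem, Peres and Shmerkin \cite{PSh} and Hochman and Shmerkin \cite{HS} showed that irrationality conditions remove all exceptions to the dimension formula. Positive measure is harder. For sums of two self-similar sets, Shmerkin and Solomyak \cite{SS} proved it outside a zero-dimensional set of scalings. Jin and Sahlsten \cite{JS} proved it for all scalings, assuming a Diophantine condition of exponent $\tau$ and $d_1+d_2>1+2\tau$. Algom, Rodriguez Hertz and Wang \cite{ARW} proved it for all scalings when one factor is nonlinear. These papers do not give interior points.

A \emph{self-similar set} in $\F$ is the attractor of finitely many contracting similarities, its \emph{generators}. We exclude single points. If a composition of generators has the form $x\mapsto\gamma x+a$, we call $\gamma$ its \emph{multiplier}. Let $\Gamma$ be the semigroup of multipliers that lie in $G$. The set is \emph{non-arithmetic} if $\Gamma$ generates a dense subgroup of $G$. On the line this means that the logarithms of two of the contraction ratios have irrational quotient.

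Self-similar sets $K_1,\ldots,K_n$ are \emph{of the same type} if they have the same generators, or if they all satisfy the open set condition and their generators have the same list of linear parts. They then have a common dimension $d$ and a common semigroup $\Gamma$.

\begin{thm}\label{main}
Let $K_1,\ldots,K_n\subset\F$ be non-arithmetic self-similar sets of the same type, and let $\K=K_1\times\cdots\times K_n$. Let $\pi:\F^n\to\R^k$ be any surjective linear map. If $\F=\C$, assume that $\pi$ is complex linear or that some generator reverses orientation.

\emph{(i)} If $\m>k$, then $\pi(\K)$ is the closure of its interior. More generally, if $f$ is a $C^1$ map defined near $p\in\K$ with $Df(p)=\pi$, then $f(p)$ is in the closure of the interior of $f(\K)$.

\emph{(ii)} If $\m\le k$, then $\dim_H\pi(\K)=\m$. If moreover the open set condition holds and $d<m$, then $\pi(\K)$ has zero Lebesgue measure.
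\end{thm}

Thus, under the open set condition and for $d<m$, every one of these projections satisfies Palis's dichotomy, and $\m$ decides which case occurs. The main assertion is (i). The dimension formula is essentially a consequence of \cite{LM} and \cite{HS}, and we include its short proof.

\begin{cor}\label{cor}
Let $K\subset\F$ be a non-arithmetic self-similar set of dimension $d$, and let $n\ge2$.

\emph{(a)} If $nd>m$, then $t_1K+\cdots+t_nK$ has non-empty interior for all non-zero $t_i\in\F$.

\emph{(b)} If $nd>(n-1)m$, then $K\cap(K+y_2)\cap\cdots\cap(K+y_n)\ne\emptyset$ for all $(y_2,\ldots,y_n)$ in a non-empty open set.

\emph{(c)} If $n\ge3$ and $nd>(n-2)m$, then $K$ contains a similar copy of every $n$-point configuration in a non-empty open set of configurations.
\end{cor}

Each conclusion fails, for reasons of dimension, when the inequality is reversed. Non-arithmeticity cannot be dropped either. The set $K$ of numbers in $[0,1]$ with digits $0,1,2$ in base $8$ has $d>1/2$, while $K+K$ has measure zero.

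Theorem \ref{main} does not settle the problems of \cite{LM} in full. It does not cover nonlinear factors, factors with unrelated contraction ratios, or factors in $\R^3$ and beyond. The interior is shown to persist under $C^1$ perturbations of the map and under changes of the translation parts, but not under perturbations of the ratios.

The proof rests on the fact that two independent translates of a small set meet in a set whose measure is the square of the original one. Rogers \cite{Ro} used this to construct lattice coverings. In our setting the fine digits of $t$ supply the independence, once for each doubling of the scale. We combine this with three known devices: the removal of a sparse set of digits with Fourier decay \cite{Sh14,SS}, recurrent compact sets \cite{MY}, and approximation by homogeneous subsets \cite{PSh}.

\section{Statement of the main results}

Lebesgue measure is denoted by $|\cdot|$, and balls are closed. For $\beta\in\F$ with $0<|\beta|<1$ and a finite set $D\subset\F$, let
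$$K(\beta,D)=\Big\{\sum_{j\ge0}\beta^ja_j:\ a_j\in D\Big\},\qquad b=1/|\beta|.$$
The \emph{natural measure} on this set is obtained by choosing the digits $a_j$ independently and uniformly. The set is \emph{strongly separated} if the pieces $a+\beta K(\beta,D)$, $a\in D$, are disjoint. Its dimension is then $d=\log\#D/\log b$, and the natural measure of a ball of radius $\rho$ is $O(\rho^d)$.

\begin{defn}
A \emph{homogeneous system for $\pi$} is a list of strongly separated sets $K(\beta,D_1),\ldots,K(\beta,D_n)$ with the same $\beta$, where $\beta$ is real or $\pi$ is complex linear. Its \emph{measure} $\mu$ is the product of the natural measures, and its number $\m$ is given by \eqref{defm}. The system is \emph{spanning} if each $D_i$ affinely spans $\F$ over $\R$.
\end{defn}

For such a system, multiplication by $\beta$ is a similarity of $\R^k$, and $\pi_t(\beta x)=\beta\pi_t(x)$.

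\begin{thm}\label{key}
Consider a homogeneous system for $\pi$, with product set $\K'$.

\emph{(i)} If the system is spanning and $\m>k$, then $(\pi_t)_*\mu$ has a H\"older continuous density for almost every $t\in\F^n$.

\emph{(ii)} If $s<\min(k,\m)$, then $\dim_H\pi_t(\K')\ge s$ for all $t$ in a non-empty open subset of $G^n$.
\end{thm}

To state the main tool, fix $A\ge2$ and let $T=\{t\in\F^n:1/A\le|t_i|\le A\}$. The letter $C$ denotes constants that do not depend on $t\in T$ or on the scales. Let $\mu^H$ be the law of the sum of the first $H$ terms of the digit series. Then $\mu=\mu^H*\beta^H\mu$, where $\beta^H\mu$ is the image of $\mu$ under multiplication by $\beta^H$. Put $\nu_t=(\pi_t)_*\mu$ and, for $l\le H$,
\begin{align*}
Q_H(t)&=\sup_x\nu_t(B(x,b^{-H})),\\
Q_H^l(t)&=\max_i\sup_{x,z}\ \mu\{p:|\pi_tp-x|\le b^{-H},\ |p_i-z|\le b^{-l}\}.
\end{align*}

\begin{lem}[Two-point Lemma]\label{two}
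For every $R\ge1$ there is $C_1$ with the following property. Let $1\le l\le H$, and let $\Omega\subset\F^n$ be a cube of side $b^{-H-l}$ containing a point $t_0\in T$. Let $E\subset B(0,R)\subset\R^k$ be a Borel set, and let $W\subset\R^k$ be a union of $w$ balls of radius $b^{-H}$. Suppose that $M,\theta>0$ satisfy
$$Q_H(t_0)\le M,\qquad Q_H^l(t_0)\le\theta M/C_1.$$
Then the sets
$$Y_t=\big\{x\in W:\ \mu^H\{p:\beta^{-H}(x-\pi_tp)\in E\}\ge\theta M\big\}$$
satisfy
$$\frac1{|\Omega|}\int_\Omega|Y_t|\,dt\le C_1\,\theta^{-2}\,b^{2kl}\,wb^{-kH}\,|E|^2.$$
\end{lem}

Three further lemmas lead from almost every parameter to every parameter. In the last two, the $K_i$ and $\pi$ are as in Theorem \ref{main}. A \emph{tuple} is a map $F=(F_1,\ldots,F_n)$ of $\F^n$, where $F_i$ is a composition of generators of $K_i$ with multiplier $\gamma_i\in\Gamma$. Its multiplier is $(\gamma_1,\ldots,\gamma_n)$.

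\begin{lem}\label{cover}
Consider a homogeneous system for $\pi$ with product set $\K'$, and suppose that $\nu_t$ has a continuous density. Let $V\subset\F^n$ be a large ball about $0$. There is $\eps>0$ such that $g(\K')$ has non-empty interior for every $C^1$ map $g:V\to\R^k$ with $\sup\|Dg-\pi_t\|\le\eps$.
\end{lem}

\begin{lem}\label{sub}
For every $\eps>0$ there is a spanning homogeneous system for $\pi$ with $K(\beta,D_i)\subset K_i$ and $\dim_HK(\beta,D_i)>d-\eps$. Here $\beta\in\Gamma$, and the maps $x\mapsto\beta x+a$, $a\in D_i$, are compositions of generators of $K_i$ that send $K_i$ to disjoint sets.
\end{lem}

\begin{lem}\label{dense}
Let $U\subset G^n$ be non-empty and open. There is $c>0$ such that, for every $p\in\K$ and every small $\rho>0$, some tuple $F$ has $F(\K)\subset B(p,\rho)$ and has its multiplier in $c\rho\,U$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
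(i) By Lemma \ref{sub}, $\K$ contains the product set $\K'$ of a spanning homogeneous system that still has $\m>k$. By Theorem \ref{key}(i), there is $t\in G^n$ for which $\nu_t$ has a continuous density. Take $V$ and $\eps$ from Lemma \ref{cover}, and apply Lemma \ref{dense} to a small neighbourhood $U$ of $t$. For all small $\rho$, the resulting tuple $F$ sends $V$ into $B(p,C\rho)$, and the derivative of $g=(c\rho)^{-1}f\circ F$ is within $\eps$ of $\pi_t$ on $V$. Hence $f(F(\K'))$ has non-empty interior. This set lies in $f(\K)$ and within $O(\rho)$ of $f(p)$. Taking $f=\pi$ and all $p\in\K$ gives the first assertion.

(ii) Self-similar sets have equal Hausdorff and box dimensions \cite{Fa}. Since $\pi(\K)\subset\pi(\prod_{i\in I}K_i)+\pi(\F^{I^c})$ for every $I$, we get $\dim_H\pi(\K)\le\m$. Given $s<\m$, choose by Lemma \ref{sub} a system whose number \eqref{defm} exceeds $s$. Let $U$ be the open set of Theorem \ref{key}(ii). By Lemma \ref{dense}, $\pi(\K)$ contains a homothetic copy of $\pi_t(\K')$ for some $t\in U$. So its dimension is at least $s$.

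The statement about measure is now clear if $\m<k$. The case $\m=k$ is Proposition \ref{crit} below.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In (a), take $\pi(x)=\sum t_ix_i$. Then $k=m$ and $\m=\min(nd,d+m)$. In (b), take $\pi(x)=(x_1-x_j)_{j\ge2}$. Then $k=(n-1)m$ and $\m=nd$.

In (c), take $f(x)=\big((x_j-x_1)/(x_2-x_1)\big)_{j\ge3}$ and a point $p\in K^n$ with distinct coordinates. The map $Df(p)$ is $\F$-linear, and its kernel is spanned by $(1,\ldots,1)$ and $p$. No non-zero vector of this kernel has two vanishing coordinates. Hence $k=(n-2)m$, $r(I)=m\min(|I|,n-2)$ and $\m=\min(nd,d+k)$.
\end{proof}

\begin{rem}
The proof of (i) applies to any non-arithmetic sets $K_i$, of possibly different dimensions, that contain a spanning homogeneous system for $\pi$ with $\m>k$. The common ratio $\beta$ is what keeps the parameter $t$ fixed under renormalization.
\end{rem}

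\begin{rem}
For $n=1$ and $\F=\C$, the proof of (i) uses only that the arguments of the elements of $\Gamma$ are dense, because the modulus of $t$ is then irrelevant. Thus, if the orthogonal parts of the generators of $K$ generate a dense subgroup of $O(2)$ and $\dim_HK>1$, every projection of $K$ to a line contains an interval. With $SO(2)$ in place of $O(2)$, Rapaport \cite{Ra} constructed a self-similar measure of dimension greater than $1$ with singular projections.
\end{rem}

\section{Proof of the main results}

A property of $(t,H)$ holds \emph{typically} if there is $\sigma>0$ such that, for all large $H$, it fails only for $t$ in a subset of $T$ of measure at most $b^{-\sigma H}$. Finitely many typical properties, at scales comparable to $H$, hold together typically.

A point distributed according to $\mu$ is within $Cb^{-H}$ of the sum of its first $H$ terms. Also, a ball of radius $Cb^{-H}$ is covered by boundedly many balls of radius $b^{-H}$. So $Q_H$ and $Q_H^l$ change by at most a bounded factor if we replace $\mu$ by $\mu^H$, multiply the radii by a constant, or move $t$ by $O(b^{-H})$. We use this without comment. Self-similarity gives
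\begin{equation}\label{ss}
\nu_t(B(x,\rho))=\int\nu_t\big(B(\beta^{-H}(x-\pi_tp),b^H\rho)\big)\,d\mu^H(p),
\end{equation}
and therefore
\begin{equation}\label{subm}
Q_{H+L}(t)\le CQ_H(t)Q_L(t).
\end{equation}

We first show that $\nu_t$ typically has no heavy balls. Bounds of this kind are obtained from inverse theorems in \cite{Sh19,CS}. For typical $t$, the Two-point Lemma is enough.

\begin{prop}\label{frost}
For every homogeneous system for $\pi$ and every $s<\min(k,\m)$, typically $Q_H(t)\le b^{-sH}$.
\end{prop}

\begin{proof}
We use induction on $n$. The case $k=0$, which includes $n=0$, is trivial.

\emph{Step 1.} Let $0<\alpha<1$, $l=\lceil\alpha H\rceil$ and $s+\kappa<\m$. We claim that
\begin{equation}\label{spread}
\text{if typically }Q_H\le b^{-sH},\text{ then typically }Q_H^l\le b^{-sH-\kappa l}.
\end{equation}
Let $Q^{(i)}$ be the function $Q$ of the system with the $i$-th factor deleted, for the restriction of $\pi$, regarded as a map onto its image. Write $p=p'+\beta^lp''$, where $p'$ has law $\mu^l$. The event in the definition of $Q_H^l$ confines $p_i'$ to a ball of radius $Cb^{-l}$. It also confines the projection of the other coordinates of $p'$ to such a ball. These two conditions are independent. Given $p'$, the event has probability at most $Q_{H-l}$. Hence
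$$Q_H^l\le C\max_i\,b^{-d_il}\,Q_l^{(i)}\,Q_{H-l}.$$
By induction, typically $Q_l^{(i)}\le b^{-s_il}$ for any $s_i$ with
$$d_i+s_i<\min_{I\ni i}\Big(\sum_{j\in I}d_j+r(I^c)\Big).$$
The right side is at least $\m$, and \eqref{spread} follows.

\emph{Step 2.} Let $\tau\ge0$ be the supremum of those $s$ for which typically $Q_H\le b^{-sH}$. Suppose that $\tau<\min(k,\m)$, and put
$$Z_H(t,\eps)=\{x:\nu_t(B(x,b^{-H}))\ge b^{-(\tau+\eps)H}\}.$$
Call $c>0$ \emph{admissible} if, for some $\eps>0$, the set $Z_H(t,\eps)$ is typically covered by at most $b^{(k-c)H}$ balls of radius $b^{-H}$. Since $\nu_t$ has mass $1$, $Cb^{(\tau+\eps)H}$ balls always suffice. So $(k-\tau)/2$ is admissible. No $c>k$ is admissible: $Z_H(t,\eps)$ would then be typically empty, contrary to the definition of $\tau$. We reach a contradiction by showing that $5c/4$ is admissible whenever $c$ is.

\emph{Step 3.} Let $c$ be admissible, with constant $\eps$, and put $\kappa=\m-\tau$. Choose $\alpha\in(0,1)$ and then $\zeta>0$ so that
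$$4\zeta<\eps,\qquad 5\zeta<\kappa\alpha,\qquad 10\zeta+2k\alpha<c/4.$$
For a large integer $N$ set
\begin{equation}\label{scales}
H=\lceil N/2\rceil,\quad L=\lfloor N/2\rfloor,\quad l=\lceil\alpha H\rceil,\quad\theta=b^{-5\zeta H},
\end{equation}
and let $M=b^{-(\tau-\zeta)H}$. Call $t_0\in T$ \emph{good} if $Q_H(t_0)\le M$, $Q_H^l(t_0)\le Mb^{-\kappa l}$, and both $Z_H(t_0,\eps)$ and $Z_L(t_0,\eps)$ are covered by $Cb^{(k-c)H}$ balls of radius $b^{-H}$. By \eqref{spread}, goodness is typical.

Partition $\F^n$ into cubes of side $b^{-H-l}$, and let $\Omega$ be one that contains a good $t_0$. For $t\in\Omega$, consider
$$Z_t'=\{x:\nu_t(B(x,2b^{-N}))\ge b^{-(\tau+\zeta)N}\}.$$
Let $E$ be the $Cb^{-L}$-neighbourhood of $Z_L(t_0,\eps)$, so that $|E|\le Cb^{-cH}$. Take $x\in Z_t'$ and apply \eqref{ss} with $\rho=2b^{-N}$. The left side is at least $M^2b^{-4\zeta H}$. The integrand is at most $CM$, and it vanishes outside a set of $\mu^H$-measure $CM$. It is at most $CMb^{-\eps H}$ unless $\beta^{-H}(x-\pi_tp)\in E$. Since $4\zeta<\eps$, for large $N$ we obtain
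$$\mu^H\{p:\beta^{-H}(x-\pi_tp)\in E\}\ge\theta M=b^{-(\tau+4\zeta)H}.$$
In particular $\nu_{t_0}(B(x,Cb^{-H}))\ge b^{-(\tau+4\zeta)H}$, so $x$ is within $Cb^{-H}$ of $Z_H(t_0,\eps)$. Thus $Z'_t\subset Y_t$ in the notation of Lemma \ref{two}, for a set $W$ that is independent of $t\in\Omega$ and has $w\le Cb^{(k-c)H}$. The lemma applies because $5\zeta<\kappa\alpha$, and it gives
$$\frac1{|\Omega|}\int_\Omega|Z_t'|\,dt\le Cb^{(10\zeta+2k\alpha-3c)H}\le Cb^{-11cH/4}.$$
Summing over the cubes and using Markov's inequality, we find that typically $|Z_t'|\le b^{-21cH/8}$. The set $Z_t'$ contains the $b^{-N}$-neighbourhood of $Z_N(t,\zeta)$. So typically $Z_N(t,\zeta)$ is covered by $C|Z'_t|b^{kN}\le b^{(k-5c/4)N}$ balls of radius $b^{-N}$.
\end{proof}

The next lemma is a form of the Erd\H os--Kahane argument; see \cite{PSS}.

\begin{lem}\label{ek}
Let $\omega$ be the measure of a spanning homogeneous system for $\pi$. Suppose that $\ker\pi$ contains a vector $v$ with all $v_i\ne0$. Let $2^a\ge2mn$ and $J=N-\lfloor N/2^a\rfloor$. There is $\delta>0$ such that typically
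$$\big|\widehat{(\pi_t)_*\omega^J}(\xi)\big|\le b^{-\delta N}\quad\text{whenever } b^N/2\le|\xi|\le4b^{N+1}.$$
\end{lem}

\begin{proof}
We use the kernel $e^{-2\pi i\langle\xi,x\rangle}$, with $\langle z,z'\rangle=\operatorname{Re}(z\bar z')$ on $\F$. Let $\varphi_i$ be the Fourier transform of the uniform measure on $D_i$. Choose $m$ linearly independent differences of elements of $D_i$, and let $\Lambda_i\subset\F$ be the lattice dual to them. Then $|\varphi_i(z)|\le\exp(-\operatorname{dist}(z,\Lambda_i)^2/C)$. Write $y=\pi^T\xi$ and $s_i=\bar t_iy_i$, so that $|s|$ is comparable to $b^N$. We have
$$\widehat{(\pi_t)_*\omega^J}(\xi)=\prod_i\prod_{j<J}\varphi_i(\bar\beta^js_i).$$

Suppose that this exceeds $b^{-\delta N}$ in modulus. Fix $i$, let $z_j\in\Lambda_i$ be nearest to $\bar\beta^js_i$, and let $e_j$ be the distance between them. Then $\sum_{j<J}e_j^2\le C\delta N$ and
$$|z_{j-1}-\bar\beta^{-1}z_j|\le e_{j-1}+be_j.$$
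So $z_j$ determines $z_{j-1}$ up to $C$ choices. It determines it uniquely when $e_{j-1}$ and $e_j$ are both below a small constant, and this fails for at most $C\delta N$ indices. There are at most $Cb^{m(N-J)}$ possibilities for $z_{J-1}$. For small $\delta$, the number of possibilities for $z_0$ is therefore at most
$$Cb^{m(N-J)}\sum_{u\le C\delta N}\binom Nu C^u\le Cb^{m(N-J)+N/(4n)}.$$
Consequently $s$ lies within a bounded distance of one of at most $Cb^{3N/4}$ points $z\in\F^n$. These points do not depend on $t$ or $\xi$, and we may assume that $|z|\ge b^N/C$.

Since $\sum\langle y_i,v_i\rangle=0$, the point $z$ satisfies $|\sum_i\operatorname{Re}(\bar z_iv_i/t_i)|\le C$. In the coordinates $1/t_i$ this describes a slab of width $O(b^{-N})$. So the exceptional parameters have measure at most $Cb^{-N/4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
(ii) Let $s<s'<\min(k,\m)$. For large $H$, Proposition \ref{frost} gives $t\in T\cap G^n$ with $Q_H(t)\le b^{-s'H}$. For all $t'$ near $t$, \eqref{subm} gives $Q_{jH}(t')\le(Cb^{-s'H})^j\le b^{-sjH}$ for every $j\ge1$. The mass distribution principle finishes the proof.

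(i) Choose an integer $P$ so large that $\m>k$ remains true for the dimensions $(1-1/P)d_i$. Separate the digits whose position is divisible by $P$ from the others. This writes the measure of the system as a convolution of the measures of two homogeneous systems with ratio $\beta^P$. The first has digit sets $\beta D_i+\cdots+\beta^{P-1}D_i$, and the second has digit sets $D_i$.

We now change notation. The letter $\beta$ stands for $\beta^P$, the two measures are $\mu$ and $\omega$, and $Q$, $\m$, $d_i$ refer to $\mu$. Thus $\m>k$, and we must study $(\pi_t)_*(\mu*\omega)$.

For each $i$ we have $r(\{i\}^c)>k-d_i\ge k-m$. By a dimension count, $\ker\pi$ is not contained in $\{x_i=0\}$. So $\ker\pi$ contains a vector with no zero coordinate, and Lemma \ref{ek} applies to $\omega$.

Let $\chi$ be a radial Schwartz function on $\R^k$ with $\widehat\chi=1$ on $B(0,1)$ and $\widehat\chi=0$ outside $B(0,2)$. For a function $u$ write $u_N(x)=b^{kN}u(b^Nx)$, and let $\psi=\chi_1-\chi$. For integers $a\ge0$ define
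$$f^a_{t,N}=\psi_N*(\pi_t)_*\big(\mu*\beta^{N-\lfloor N/2^a\rfloor}\omega\big).$$
The functions $f^0_{t,N}$ are the Littlewood--Paley pieces of $(\pi_t)_*(\mu*\omega)$. With $H=\lceil N/2\rceil$, $L=\lfloor N/2\rfloor$ and $J=N-\lfloor N/2^a\rfloor$, we have
\begin{align}
f^{a+1}_{t,N}(x)&=b^{kH}\int f^a_{t,L}\big(\beta^{-H}(x-\pi_tp)\big)\,d\mu^H(p),\label{rec1}\\
f^0_{t,N}&=\big((\pi_t)_*\omega^J\big)*f^a_{t,N}.\label{rec2}
\end{align}
The rapid decay of $\psi$ and $\nabla\psi$ gives, for a constant $R$,
\begin{equation}\label{bounds}
\begin{aligned}
\|f^a_{t,N}\|_\infty&\le Cb^{kN}Q_N(t),\\
\|f^a_{t,N}-f^a_{t_0,N}\|_\infty&\le Cb^{kN-l}Q_N(t_0)&&\text{if }|t-t_0|\le Cb^{-N-l},\\
|f^a_{t,N}(x)|&\le Cb^{-(k+1)N}&&\text{if }|x|\ge R.
\end{aligned}
\end{equation}

Call a real number $c$ \emph{$a$-admissible} if, for some $\eps\in(0,1)$, typically
$$\big|\{x:|f^a_{t,N}(x)|>b^{-\eps N}\}\big|\le b^{-cN}.$$
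This remains true when $\eps$ is decreased. Let $c_a$ be the supremum of the $a$-admissible numbers. The last line of \eqref{bounds} shows that $c_a\ge0$.

\emph{Step 1: $c_{a+1}\ge c_a$.} Let $c$ be $a$-admissible, let $\alpha>0$ be small, and put $\kappa=\m-k$. We may take $\eps\le\alpha/2$. Choose $\zeta>0$ with $3\zeta<\eps$ and $5\zeta<\kappa\alpha$. Use the notation \eqref{scales}, and put $M=b^{-(k-\zeta)H}$. By Proposition \ref{frost} and \eqref{spread}, a typical $t_0$ satisfies $Q_H(t_0)\le M$ and $Q_H^l(t_0)\le Mb^{-\kappa l}$. Typically also the set
$$E=\{|f^a_{t_0,L}|>b^{-\eps L}\}\subset B(0,R)$$
has measure at most $b^{-cL}$.

Let $\Omega$ be a cube of side $b^{-H-l}$ containing such a $t_0$, and let $t\in\Omega$. By \eqref{bounds}, $|f^a_{t,L}|\le Cb^{\zeta H}$ everywhere, and $|f^a_{t,L}|\le Cb^{-\eps H}$ outside $E$. In \eqref{rec1}, the points $p$ with $|\beta^{-H}(x-\pi_tp)|\le R$ have $\mu^H$-measure at most $CM$. The other points contribute at most $Cb^{-L}$. Therefore
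$$|f^{a+1}_{t,N}(x)|\le Cb^{2\zeta H}M^{-1}\mu^H\{p:\beta^{-H}(x-\pi_tp)\in E\}+Cb^{(\zeta-\eps)H}.$$
For large $N$ it follows that $\{|f^{a+1}_{t,N}|>b^{-\zeta N}\}\subset Y_t$, where $W$ is a cover of $B(0,R)$ with $w\le Cb^{kH}$. By Lemma \ref{two}, the mean of $|Y_t|$ over $\Omega$ is at most $Cb^{(10\zeta+2k\alpha-2c)H}$. Summing over a partition into cubes and using Markov's inequality, we see that $c-6\zeta-k\alpha$ is $(a+1)$-admissible. Both $\alpha$ and $\zeta$ can be arbitrarily small, so $c_{a+1}\ge c_a$.

\emph{Step 2: $c_0\ge c_a+\delta$, for $a$ and $\delta$ as in Lemma \ref{ek}.} Let $c$ be $a$-admissible with constant $\eps$, and let $0<\zeta<\min(\eps,\delta/5)$. Put $f=f^a_{t,N}$ and $E=\{|f|>b^{-\eps N}\}$. Typically $|E|\le b^{-cN}$ and $\|f\|_\infty\le Cb^{\zeta N}$.

Take a Schwartz function $\phi$ whose Fourier transform equals $1$ on the support of $\widehat\psi$ and is supported in $\{1/2\le|\xi|\le4b\}$. Then $f=\phi_N*f$. By \eqref{rec2}, $f^0_{t,N}=g_1+g_2$, where
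$$g_1=\big((\pi_t)_*\omega^J\big)*\phi_N*(f1_E),\qquad\|g_2\|_\infty\le Cb^{-\eps N}.$$
By Lemma \ref{ek} and Plancherel's theorem, typically $\|g_1\|_2^2\le Cb^{(2\zeta-2\delta-c)N}$. Hence typically
$$\big|\{|f^0_{t,N}|>b^{-\zeta N}\}\big|\le Cb^{(4\zeta-2\delta-c)N}\le b^{-(c+\delta)N}.$$

\emph{Step 3.} The first two steps give $c_0\ge c_0+\delta$, so $c_0=\infty$. Take a $0$-admissible $c>k(k+2)$, with constant $\eps$. We always have $|\nabla f^0_{t,N}|\le Cb^{(k+1)N}$. So if $|f^0_{t,N}|$ exceeds $2b^{-\eps N}$ somewhere, it exceeds $b^{-\eps N}$ on a ball of radius $b^{-(k+2)N}/C$. For large $N$ this ball has measure greater than $b^{-cN}$. Therefore typically
$$\|f^0_{t,N}\|_\infty\le2b^{-\eps N}.$$
By the Borel--Cantelli lemma, for almost every $t\in T$ this holds for all large $N$. Then
$$(\pi_t)_*(\mu*\omega)=\chi*(\pi_t)_*(\mu*\omega)+\sum_{N\ge0}f^0_{t,N}$$
converges uniformly, and the sum is H\"older continuous by Bernstein's inequality. Finally let $A\to\infty$.
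\end{proof}

\begin{proof}[Proof of Lemma \ref{two}]
Call a pair $(p,p')$ \emph{spread} if $|p_i-p'_i|>b^{-l}$ for every $i$. Let $t\in\Omega$ and $x\in Y_t$, and put $S=\{p\in\operatorname{supp}\mu^H:\beta^{-H}(x-\pi_tp)\in E\}$. Every $p\in S$ satisfies $|\pi_{t_0}p-x|\le Cb^{-H}$. So, for fixed $p$, the points $p'\in S$ for which $(p,p')$ is not spread have measure at most $CQ_H^l(t_0)$. This is at most $\theta M/2$ if $C_1$ is large. The spread pairs in $S\times S$ therefore have measure at least $\theta^2M^2/2$.

All these pairs belong to the set $\mathcal P$ of spread pairs such that $\pi_{t_0}p$ is within $Cb^{-H}$ of both $W$ and $\pi_{t_0}p'$. The set $\mathcal P$ does not depend on $t$ or $x$, and $(\mu^H\times\mu^H)(\mathcal P)\le CwM^2$. Integrating in $x$ gives
\begin{equation}\label{pairs}
\tfrac12\theta^2M^2|Y_t|\le b^{-kH}\iint_{\mathcal P}\big|E\cap\big(E+\beta^{-H}\pi_t(p'-p)\big)\big|\,d\mu^H(p)\,d\mu^H(p').
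\end{equation}

Fix a spread pair, and let $t$ be uniform in $\Omega$. The numbers $\beta^{-H}t_i(p_i'-p_i)$ are independent, and each is uniform on an interval or square of side at least $b^{-2l}$. Their joint law is thus at most $C$ times the uniform law on a box with sides parallel to the real axes and of length at least $b^{-2l}$. Choose $k$ real coordinates on which $\pi$ is invertible, and condition on the others. This shows that $\beta^{-H}\pi_t(p'-p)$ has density at most $Cb^{2kl}$. The mean over $\Omega$ of the integrand in \eqref{pairs} is therefore at most
$$Cb^{2kl}\int_{\R^k}|E\cap(E+y)|\,dy=Cb^{2kl}|E|^2.$$
The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
Let $h$ be the density. Choose $R$ with $\pi_t(\K')\subset B(0,R)$, and put $h_0=1/(4|B(0,2R)|)$. Since $\max h\ge4h_0$, the compact set $X=\{h\ge h_0\}$ has non-empty interior. It contains the $\rho$-neighbourhood of $\{h\ge2h_0\}$ for some $\rho>0$. Self-similarity gives
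$$h(x)=b^{kH}\int h\big(\beta^{-H}(x-\pi_tp)\big)\,d\mu^H(p).$$
The integrand vanishes outside a set of measure at most $\nu_t(B(x,2Rb^{-H}))$. By uniform continuity we can fix $H$ so that this measure is at most $2h(x)b^{-kH}|B(0,2R)|$ for all $x\in X$. Hence for every $x\in X$ there is $p\in\operatorname{supp}\mu^H$ with
\begin{equation}\label{return}
h\big(\beta^{-H}(x-\pi_tp)\big)\ge2h_0.
\end{equation}

If the radius $R_1$ of $V$ is large, then $p+\beta^HV\subset V$ for all these $p$. Put $\eps=\rho b^{-H}/R_1$. Let $\mathcal G$ be the family of $C^1$ maps $g:V\to\R^k$ with $g(0)=0$ and $\sup\|Dg-\pi_t\|\le\eps$. As $\beta$ commutes with $\pi_t$, this family is invariant under
$$g\longmapsto g_p,\qquad g_p(y)=\beta^{-H}\big(g(p+\beta^Hy)-g(p)\big).$$
Moreover $|g(p)-\pi_tp|\le\rho b^{-H}$. So by \eqref{return}, for every $g\in\mathcal G$ and $x\in X$ there is $p$ with $x'=\beta^{-H}(x-g(p))\in X$. Repeat this with $(g_p,x')$ in place of $(g,x)$. After $j$ steps,
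$$x\in g\big(p^{(1)}+\beta^Hp^{(2)}+\cdots+\beta^{(j-1)H}p^{(j)}\big)+\beta^{jH}X.$$
Letting $j\to\infty$ gives $x\in g(\K')$. Thus $X\subset g(\K')$ for all $g\in\mathcal G$, and any $g$ as in the lemma is a translate of a member of $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sub}]
We follow \cite[Proposition 6]{PSh}, and also adjust the linear part. Take a ball $V\subset\F$ that every generator maps into itself. For small $\rho$, consider the words in the generators whose ratio first drops below $\rho$ at the last letter.

At least $\rho^{-(d-\eps/3)}$ of these words have pairwise disjoint images of $V$, simultaneously for all $K_i$. If the generators coincide, take a maximal disjoint family: its balls, enlarged by a constant factor, cover $K_1$. Under the open set condition there are at least $\rho^{-d}/C$ words, and each ball meets boundedly many others \cite{Hu}, so a greedy choice works.

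The linear part of such a word is $x\mapsto\gamma x$ or $x\mapsto\gamma\bar x$. Here $\gamma$ is a monomial of degree $O(\log(1/\rho))$ in finitely many fixed numbers. By the pigeonhole principle, at least $\rho^{-(d-\eps/2)}$ of the chosen words have the same linear part.

If $\F=\R$, replace this family by all compositions $uv$ of two of its members. Their multiplier is positive.

If $\F=\C$, first compose on the right with one of finitely many fixed words, so that the common linear part is multiplication by a non-real $\gamma$. Then pass to the compositions $uv$. A digit set $D$ becomes $D+\gamma D$, which spans $\C$. If some generator $g$ reverses orientation, pass finally to the compositions $ugvg$. Their multiplier is real and positive, since the square of an orientation-reversing linear similarity of $\C$ is a positive scalar. The new digit set contains a translate of the old one, so it still spans. If no generator reverses orientation, then $\pi$ is complex linear by hypothesis.

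All these operations keep the images of $V$ disjoint. For small $\rho$, the resulting sets have dimension greater than $d-\eps$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dense}]
Fix $\gamma_0\in\Gamma$. The group $G/\gamma_0^{\mathbb Z}$ is compact, and a closed subsemigroup of a compact group is a subgroup. So the image of $\Gamma$ is dense in it. Take a finite subset of $\Gamma$ whose image is sufficiently dense, and multiply by powers of $\gamma_0$. This shows that for every $\eps>0$, every sufficiently small $z\in G$ is within $\eps|z|$ of $\Gamma$.

Let $t\in U$. For each $i$, choose a composition $F_i^0$ with multiplier $\gamma_i\in\Gamma$ of size comparable to $\rho$, and with $F_i^0(K_i)\subset B(p_i,\rho/n)$. If $c$ is small, then $c\rho t_i/\gamma_i$ is approximated by an element of $\Gamma$ with small relative error. Compose $F_i^0$ on the right with the corresponding word.
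\end{proof}

It remains to treat the critical case. The accumulation of overlaps below adapts arguments of Ero\u glu \cite{Er} and Farkas \cite{Far}.

\begin{prop}\label{crit}
In the setting of Theorem \ref{main}, assume the open set condition, $d<m$ and $\m=k$. Then $|\pi(\K)|=0$.
\end{prop}

\begin{proof}
Let $I$ attain the minimum in \eqref{defm}. By Fubini's theorem it suffices to show that the image of $\prod_{i\in I}K_i$ in $\R^k/\pi(\F^{I^c})$ has measure zero. This quotient has dimension $|I|d$. So we may assume that $nd=k$. The product $\lambda$ of the normalized Hausdorff measures on the $K_i$ is then Ahlfors $k$-regular \cite{Hu}.

Let $U_N$ be the set of $t\in G^n$ with the following property. There are $\ell>0$ and tuples $F^1,\ldots,F^N$, with a common multiplier $\gamma$ and disjoint images of $\K$, such that
$$\ell<|t_i\gamma_i|<2\ell,\qquad|\pi_t(F^j(0)-F^1(0))|<\ell\qquad\text{for all }i,j.$$
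The set $U_N$ is open and invariant under positive scalars, and $(1,\ldots,1)\in U_1$. If a tuple $F$ has multiplier $\gamma'$ and $t\gamma'\in U_N$, then the tuples $FF^j$ show that $t\in U_N$. Products of vectors are taken coordinatewise.

Since $k<mn$, there is a non-zero $v\in\ker\pi$. By Lemma \ref{sub}, we can choose tuples $F^+$ and $F^-$ with multiplier $(\beta,\ldots,\beta)$ as follows. They agree in the coordinates where $v_i=0$. In every other coordinate they send $K_i$ to disjoint sets, and they are ordered so that
$$t_i^0=v_i/(F_i^+(0)-F_i^-(0))\in G.$$
Put $t_i^0=1$ when $v_i=0$. Then $\pi_{t^0}\circ F^+=\pi_{t^0}\circ F^-$. If $U_N\ne\emptyset$, Lemma \ref{dense} gives a tuple $F$ whose multiplier $\gamma'$ satisfies $t^0\beta\gamma'\in U_N$. The tuples $F^\pm FF^j$ then show that $t^0\in U_{2N}$. Hence every $U_N$ is non-empty.

Fix $N$, and apply Lemma \ref{dense} to an open subset of $U_N$ on which the same $\ell$ and $F^j$ work. We find that every small ball $B(p,\rho)$ with $p\in\K$ contains $N$ disjoint pieces $FF^j(\K)$ with the following properties, where $\ell'=c\rho\ell$. Each piece has $\lambda$-measure at least $(\ell')^k$, and all their projections lie in a ball of radius $C\ell'$. Here $C$ does not depend on $N$.

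On these projections, the Hardy--Littlewood maximal function of $\pi_*\lambda$ exceeds $N/C$. Let $E_N$ be the set where it does so. By the maximal inequality, $|E_N|\le C/N$. We have shown that $\pi^{-1}(E_N)$ carries a fixed proportion of the $\lambda$-measure of every small ball centred in $\K$. By the density theorem it has full $\lambda$-measure. The rest of $\K$ has zero $k$-dimensional Hausdorff measure, so its projection is null. Thus $|\pi(\K)|\le C/N$ for every $N$.
\end{proof}

\end{document}
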